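# Global smooth solutions of the Shigesada–Kawasaki–Teramoto system in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-species Shigesada–Kawasaki–Teramoto competition system has a global smooth solution for arbitrarily large data, on every smooth bounded domain of ℝⁿ, and for all nonnegative self- and cross-diffusion coefficients. We also prove that bounded ancient solutions of the reaction-free system are constant.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge1$, be a smooth bounded domain. The SKT system [SKT] is

$$
\begin{aligned}
u_t&=\Delta[(d_1+a_{11}u+a_{12}v)u]+u(\rho_1-c_{11}u-c_{12}v),\\
v_t&=\Delta[(d_2+a_{21}u+a_{22}v)v]+v(\rho_2-c_{21}u-c_{22}v),
\end{aligned}\tag{1.1}
$$

with $\partial_\nu u=\partial_\nu v=0$ on $\partial\Omega$. We assume $d_i>0$, $a_{ij}\ge0$, $\rho_i\in\mathbb R$, $c_{ij}\ge0$, and

$$\text{either } c_{11},c_{22}>0,\quad\text{or all } c_{ij}=0.\tag{H}$$

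This includes the standard competition model and the reaction-free model. We write (1.1) as $U_t=\Delta P(U)+R(U)$, where $U=(u,v)$.

Amann [Am] proved the following; see also [HNP, Theorem 1.1]. Nonnegative data in $W^{1,p}(\Omega)$, $p>n$, give a unique maximal nonnegative solution, smooth for $t>0$. If its lifespan is finite, its $W^{1,p}$ norm is unbounded.

Whether the lifespan can be finite is the basic regularity question for cross-diffusion. Results for related models are often conditional on such regularity. For instance, the uniqueness and convergence-rate theorems of Brocchieri and Corrias [BC] assume bounded or classical solutions.

**Previous results.** Global weak solutions were constructed by Chen and Jüngel [CJ]. For the *full system*, $a_{12}a_{21}>0$, global smooth solutions were known under restrictions such as:

- $n=1$, $d_1=d_2$, no self-diffusion (Kim [Ki]);
- small cross-diffusion (Deuring [De]);
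- $n=2$, self-diffusion sufficiently strong relative to cross-diffusion (Yagi [Ya]);
- $n\le3$, $\Omega$ convex, $d_1=d_2$, no self-diffusion (Lou–Winkler [LW]);
- algebraic conditions on the coefficients ([Kü], [LN], [Le2]).

For bounded weak solutions, partial regularity is proved in [BRZ]. The general problem is described in [HNP] as "vastly open, even for $n=2$".

For the *triangular system*, $a_{21}=0$, global regularity was known for $n=2$ [LNW], for all $n$ if $a_{11}>0$ [HNP], and for $n\le4$ if $a_{11}=a_{22}=0$ [BDD]. See [Be] for a recent account.

**New results.** We remove all these restrictions.

**Theorem 1.** *Let $p>n$ and let $u_0,v_0\in W^{1,p}(\Omega)$ be nonnegative. Then (1.1) has a unique global nonnegative solution*
$$u,v\in C([0,\infty);W^{1,p}(\Omega))\cap C^\infty(\overline\Omega\times(0,\infty)).$$

**Theorem 2.** *Every bounded nonnegative weak solution of $U_t=\Delta P(U)$ on $\mathbb R^n\times(-\infty,0)$ with $\nabla U\in L^2_{\rm loc}$ is constant.*

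Our bounds hold on finite time intervals. We do not claim bounds uniform in time, or results for three or more species.

**Method.** Theorem 2 implies that bounded solutions continue (§4). Boundedness comes from an invariant region when self-diffusion is strong (§5). Otherwise, we show that a very large solution of the full system is approximately governed by the porous medium equation. It therefore has small mean oscillation relative to its maximum, and this prevents it from reaching that maximum (§§6–7). The triangular case is treated in §8.

We use several ideas from the literature:

- invariant regions [CCS, Kü] and scalar functions of the solution [LN];
- partial regularity [BRZ] and small-BMO criteria [Le1];
- kinetic formulas for entropies [LPT];
- time-integrated fluxes [Pi, BDD] and Oleinik's test function, as in [BC];
- the Aronson–Bénilan estimate [AB].

## 2. Preliminaries

If one component vanishes initially, the problem is scalar and the result is classical. Otherwise both components are positive for $t>0$. After a time shift, assume that $U$ is smooth and positive on $\overline\Omega\times[0,T)$, with maximal time $T<\infty$. We seek a contradiction. Constants may depend on the data and on $T$.

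Put $s=u+v$, $\rho=\max(\rho_1,\rho_2,0)$ and $d_0=\min(d_1,d_2)$. Integrating (1.1) gives
$$\sup_{t<T}\int_\Omega s\le C.\tag{2.1}$$

Let $A=DP$. For a function $h(U)$, set $\mathcal D_h(\xi)=\xi^TD^2h\,A\xi$. Then
$$\partial_t h(U)=\operatorname{div}(Dh\,A\nabla U)-\sum_i\mathcal D_h(\partial_iU)+Dh\cdot R.\tag{2.2}$$

### Characteristic curves

If $a_{12}a_{21}>0$, replacing $U$ by $(a_{21}u,a_{12}v)$ reduces us to $a_{12}=a_{21}=1$. Call the new self-diffusion coefficients $a,b$. Then
$$A=\operatorname{diag}(d_1,d_2)+A_0,\qquad A_0=\begin{pmatrix}2au+v&u\\ v&u+2bv\end{pmatrix}.$$
For $u,v>0$, a diagonal conjugation makes $A_0$ symmetric, and $\det A_0=2au^2+4abuv+2bv^2$. Hence the eigenvalues of $A$ are real and at least $d_0$.

Set $\alpha=2a-1$, $\beta=2b-1$, $\delta=d_1-d_2$, and
$$m(p)=2p\big((1-a)-(1-b)p\big),$$
$$
\begin{aligned}
\mathcal F(p,U)&=up^2+(\delta+\alpha u-\beta v)p-v\\
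&=(1+\beta p)(pu-v)-m(p)u+\delta p.
\end{aligned}\tag{2.3}
$$
For $u,v>0$, $\mathcal F$ has one positive and one negative root. At a root $p$:

- $(1,p)^T$ is a right eigenvector of $A$, with eigenvalue $\lambda'=A_{11}+up$;
- $(p,-1)$ is a left eigenvector, with eigenvalue $\lambda=A_{22}-up$.

Moreover,
$$\mathcal F_p=\lambda'-\lambda=up+v/p.\tag{2.4}$$
Since $\mathcal F_u+p\mathcal F_v=-m(p)$, the *characteristic curves* $dv/du=p$ satisfy
$$\frac{d^2v}{du^2}=\frac{2p}{\mathcal F_p}\big((1-a)-(1-b)p\big),\qquad \frac{2p}{\mathcal F_p}>0.\tag{2.5}$$

### Notation and standard results

Write $B_r(x)=B(x,r)\cap\Omega$ and $Q_r(x,t)=B_r(x)\times(t-r^2,t]$. Radii are small in terms of $\Omega$ and $T$. Our estimates on cylinders are immediate for $t\le T/2$, so there is always room to enlarge a cylinder backwards in time. Spatial cutoffs satisfy $\partial_\nu\chi=0$ and $|\nabla^i\chi|\le Cr^{-i}$.

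Let $\langle f\rangle_Q$ denote the mean, and put
$$\|f\|_{q,Q}=\langle|f|^q\rangle_Q^{1/q},\qquad E_q(f;Q)=\|f-\langle f\rangle_Q\|_{q,Q}.$$
Let $[f]_r$ be the supremum of $E_1(f;Q)$ over cylinders of radius at most $r$ in the time range under consideration.

We use the following results. They hold up to a Neumann boundary, uniformly under magnification of $\Omega$. The letter $\gamma_0$ denotes a positive Hölder exponent, which may decrease from line to line.

**(S1)** For $f_t=\operatorname{div}(\lambda\nabla f)$ with $0<c\le\lambda\le C$, we have the De Giorgi–Nash Hölder estimate, the local $L^1$–$L^\infty$ bound for nonnegative subsolutions, and the weak Harnack inequality for nonnegative supersolutions [LSU, Li]. In particular, bounded ancient solutions on $\mathbb R^n$ are constant.

**(S2)** Solutions $0\le\sigma\le1$ of $\sigma_t=\kappa\Delta\sigma^2$ in $Q_r$, with $\kappa>0$ fixed, satisfy $\operatorname{osc}_{Q_{\theta r}}\sigma\le C\theta^{\gamma_0}$ [DGV]. The boundary case follows by flattening and even reflection.

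**(S3)** Linear parabolic systems satisfy the Schauder and $W^{2,1}_q$ estimates [LSU]. In particular, the Neumann heat equation has maximal $L^q$ regularity. Its semigroup gradient bound gives $\|\nabla f\|_\infty^2\le C\|f\|_\infty\|\Delta f\|_\infty$ when $\partial_\nu f=0$.

**(S4)** For $1<q<\infty$,
$$E_q(f;Q_r)\le C[f]_r,\qquad E_{2q}(f;Q_r)^2\le C[f]_r\,E_q(f;Q_r).$$
These follow from the John–Nirenberg and Fefferman–Stein inequalities [St], after mapping $B_r$ to a cube by a bi-Lipschitz map. For the second, bound the local sharp function both by $C[f]_r$ and by twice the maximal function of $f-\langle f\rangle_{Q_r}$.

**(S5)** Suppose $0<c\le\mu\le C$, $W(0)=0$, $W_t\ge0$, and $\mu^{-1}W_t-\Delta W$ is bounded. Then $W$ has a parabolic Hölder bound on $\overline\Omega\times[0,T)$ depending only on these bounds, $\Omega$ and $T$ [BDD, Theorem 4].

## 3. Four oscillation lemmas

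**Lemma 1.** *Let $2\le q<\infty$ and $\Lambda\ge1$. Let $B$ range over a compact set of matrices with positive real eigenvalues. Suppose*
$$f_t=\Lambda\Delta(Bf+G)+F\quad\text{in }Q_r,$$
*with Neumann conditions for $f$ and $G$ on $\partial\Omega$. For $\theta\le\min(1/4,1/\Lambda)$,*
$$E_q(f;Q_{\theta r})\le C\theta^{1/2}E_q(f;Q_r)+C\theta^{-(n+2)/q}\big(\|G\|_{q,Q_r}+r^2\|F\|_\infty\big),$$
*with $C$ independent of $\Lambda$ and $\theta$.*

*Proof.* Assume $\langle f\rangle_{Q_r}=0$. Let $\chi$ be supported in $B_r$ and equal to $1$ on $B_{r/2}$. Solve
$$\partial_tf_1=\Lambda\Delta(Bf_1+\chi G)+\chi F$$
on $\Omega$, starting from zero at the bottom time of $Q_r$. Triangularize $B$ and apply the dual form of scalar maximal regularity to each component in turn. This gives
$$\|f_1\|_{q,Q_r}\le C(\|G\|_{q,Q_r}+r^2\|F\|_\infty).$$

The function $f_2=f-f_1$ solves the homogeneous system in $Q_{r/2}$. Local estimates on cylinders of radius $r/4$ and duration $r^2/(16\Lambda)$ give, in $Q_{r/4}$,
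$$r|\nabla f_2|+r^2\Lambda^{-1}|\partial_tf_2|\le C\Lambda^{1/q}\|f_2\|_{q,Q_r}.$$
Finally, $\Lambda^{1/q}(\theta+\Lambda\theta^2)\le2\theta^{1/2}$. ∎

We often combine Lemma 1 with the following consequence of (S4):
$$|G|\le C|f-\langle f\rangle_{Q_r}|^2\quad\Longrightarrow\quad\|G\|_{q,Q_r}\le C[f]_rE_q(f;Q_r).\tag{3.1}$$

**Lemma 2.** *Let $V$ be continuous, let $\sigma$ be the sum of its components, and suppose $\sigma(X_0)=1$. Put*
$$r_i=\theta^ir_0,\qquad E_i=E_q(V;Q_{r_i}(X_0)),\qquad \sigma_i=\langle\sigma\rangle_{Q_{r_i}(X_0)}.$$
*Suppose $\sigma_0<1/2$, and $E_{i+1}\le\frac12E_i+e_i$ whenever $\sigma_i\ge1/2$, where $e_i\ge0$. Then*
$$1\le C\theta^{-(n+2)/q}\Big([V]_{r_0}+\sum_i e_i\Big).$$

*Proof.* Since $\sigma_i\to1$, there is a last index $i_0$ with $\sigma_{i_0}<1/2$. By (S4) and the recursion, $\sum_{i\ge i_0}E_i\le C([V]_{r_0}+\sum e_i)$. Now sum $|\sigma_{i+1}-\sigma_i|\le C\theta^{-(n+2)/q}E_i$ over $i\ge i_0$. ∎

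**Lemma 3.** *On a dilate of $\Omega$, suppose $e_\tau=\Delta\pi+F$ for $0<\tau<K^2$, with $e(0)=0$ and $\partial_\nu\pi=0$. Assume $|\pi|\le C$ and $e\pi\ge c\pi^2-g$, where $g\ge0$. With $\omega=\exp(-|x|/K)$,*
$$\iint\omega\pi^2\le C\iint\omega\,(g+K^2\|F\|_\infty).$$

*Proof.* Put $\Pi=\int_0^\tau\pi$. Multiplying $\Delta\Pi=e-\int_0^\tau F$ by $\omega\pi$ gives
$$\frac12\frac d{d\tau}\int\omega|\nabla\Pi|^2+c\int\omega\pi^2\le\int\omega(g+CK^2\|F\|_\infty)+\frac1K\int\omega|\pi||\nabla\Pi|.$$
Apply Young's and Gronwall's inequalities. ∎

**Lemma 4.** *Suppose $0<\sigma\le1$ is a smooth Neumann solution on $\Omega$ of $\sigma_t=\Delta(\kappa\sigma^2+G)+F$, with $|G|\le1$ and $\partial_\nu G=0$. For $\theta\le1/2$,*
$$E_1(\sigma;Q_{\theta r})\le C\theta^{\gamma_0}+C\theta^{-(n+2)}\big([G]_r+r^2\|F\|_\infty\big)^{1/4}.$$

*Proof.* Subtract $\langle G\rangle_{Q_r}$ from $G$ and rescale to a unit cylinder centred at the origin. Chaining overlapping unit cylinders gives $\iint e^{-|x|}|G|\le C[G]_r$.

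Let $\tilde\sigma$ solve $\tilde\sigma_t=\kappa\Delta\tilde\sigma^2$ with the same data at the bottom time. Lemma 3 applies with
$$K=1,\qquad e=\sigma-\tilde\sigma,\qquad \pi=\kappa(\sigma^2-\tilde\sigma^2)+G,\qquad g=C|G|.$$
Since $|e|^4\le C(\pi^2+|G|)$, the result follows from (S2). ∎

## 4. Bounded solutions

On any square $[0,L]^2$ there is a smooth uniformly convex $h$ with $\mathcal D_h$ positive definite. If $a_{21}=0$, take $h=u^2+Kv^2$ with $K$ large. For the full system, take
$$h=(u+d_0)\log(u+d_0)+(v+d_0)\log(v+d_0).$$
Indeed, the diagonal entries of $D^2h\,A$ then have product at least $1$, and the off-diagonal entries lie in $[0,1)$.

Apply (2.2) to $h$ minus its tangent plane at $\bar U\in[0,L]^2$. For solutions with values in $[0,L]^2$, we obtain
$$\sup_t\int_{B_{r/2}}|U-\bar U|^2+\iint_{Q_{r/2}}|\nabla U|^2\le \frac C{r^2}\iint_{Q_r}|U-\bar U|^2+Cr^{n+2}\|R\|_\infty,\tag{4.1}$$
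where the supremum is over the times of $Q_{r/2}$.

Let $\mathcal S$ be the class of solutions in Theorem 2 with values in $[0,L]^2$. Time mollification justifies (2.2) and (4.1) for them. The class is invariant under parabolic dilations and backward translations. By (4.1) and the Aubin–Lions lemma, it is compact in $L^q(Q_r)$ for all finite $q,r$.

**Lemma 5.** *There is $\varepsilon_0>0$ such that every $U\in\mathcal S$ with $E_1(U;Q_1)\le\varepsilon_0$ is smooth on $\overline{Q_{1/4}}$, with uniform bounds. Consequently, if $E_1(U;Q_r(X))\le\varepsilon_0$ for a fixed $X$ and arbitrarily large $r$, then $U$ is constant.*

*Proof.* Let $q=2+2/n$, $\bar U=\langle U\rangle_{Q_r}$ and $W=U-\bar U$. Since $P$ is quadratic,
$$W_t=\Delta(A(\bar U)W+G),\qquad |G|\le C|W|^2.\tag{4.2}$$
By (4.1) and the parabolic Sobolev inequality, $\|W\|_{2+4/n,Q_{r/2}}\le CE_q(U;Q_r)$. As $W$ is bounded,
$$\|G\|_{q,Q_{r/2}}\le CE_q(U;Q_r)^{(2+4/n)/q}.$$
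The exponent exceeds $1$. Lemma 1 therefore gives geometric decay of a sufficiently small excess, at every centre in $Q_{1/2}$. Campanato's criterion gives a Hölder bound, and Schauder theory gives smoothness.

For the last assertion, rescaling shows that $U$ is constant up to the time of $X$. Its mean oscillation on $Q_r(0,0)$ then tends to zero as $r\to\infty$. Rescaling once more shows that it is constant everywhere. ∎

Call a nonconstant affine function $y(U)$ *invariant* if
$$Dy\cdot P(U)=\mu(U)y(U)+\text{const},$$
where $\mu$ is affine and positive on the closed quadrant. Then $y_t=\Delta(\mu y)$ along solutions in $\mathcal S$. Both $u$ and $v$ are invariant.

**Lemma 6.** *If $U\in\mathcal S$ is nonconstant, $y$ is invariant and $y(U)\ge0$, then $\operatorname{ess\,inf}y(U)>0$.*

*Proof.* First, let $V\in\mathcal S$ satisfy $y(V)\ge0$, with $y(V)=0$ on some $Q_{2\varrho}(0,0)$. We claim that $y(V)\equiv0$ and that $V$ is constant.

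For $L'>0$, put $\psi=\varrho^2-L't-|x|^2$ and $\varphi=e^{Kt}\psi_+^3$. Then
$$\varphi_t+\mu\Delta\varphi=e^{Kt}\psi_+\big(K\psi^2-3L'\psi-6n\mu\psi+24\mu|x|^2\big).$$
This is nonnegative for large $K$, because $|x|^2\ge\varrho^2-\psi$. Thus $\int y(V)\varphi\,dx$ is nonnegative, nondecreasing, and zero near $t=0$. As $L'$ is arbitrary, $y(V)\equiv0$.

The direction of the line $\{y=0\}$ is a right eigenvector of $A$ along that line. So $V$ solves a scalar uniformly parabolic equation, and (S1) proves the claim.

By the claim and compactness, there is $\eta>0$ such that
$$V\in\mathcal S,\quad y(V)\ge0,\quad\langle y(V)\rangle_{Q_1}\le\eta\quad\Longrightarrow\quad E_1(V;Q_1)\le\varepsilon_0.\tag{4.3}$$
By Lemma 5, for each $X$ we therefore have $\langle y(U)\rangle_{Q_r(X)}>\eta$ for all large $r$.

Suppose $y(U(X_i))\to0$ at Lebesgue points $X_i$. Choose $r_i$ with $\langle y(U)\rangle_{Q_{r_i}(X_i)}=\eta$, and rescale these cylinders to $Q_1$. By (4.3) and Lemma 5, the rescaled solutions are uniformly smooth on $\overline{Q_{1/4}}$. A limit $V$ satisfies
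$$y(V(0,0))=0,\qquad \langle y(V)\rangle_{Q_1}=\eta.$$
The strong maximum principle gives $y(V)=0$ in $Q_{1/4}$. This contradicts the claim. ∎

**Proof of Theorem 2.** If $a_{21}=0$, apply (S1) first to $v$ and then to $u$. The case $a_{12}=0$ is symmetric.

Consider the full system, and suppose that $U$ is nonconstant. By Lemma 6, it takes values in a compact rectangle of the open quadrant.

If $a=b=1$, then for $\kappa>\max(d_1,d_2)$ the function
$$y_\kappa=1-\frac u{\kappa-d_1}-\frac v{\kappa-d_2}$$
is invariant, with $\mu=\kappa+s$. By continuity, some $\kappa$ satisfies $\operatorname{ess\,inf}y_\kappa(U)=0$. This contradicts Lemma 6.

Otherwise, $(1-a)-(1-b)p$ has no zero on at least one of the half-lines $p>0$ and $p<0$. Use the corresponding root $p(U)$. On the rectangle, the equation $dv/du=p$ has a smooth first integral $z$ with $z_v\ne0$: extend the slope field boundedly and label the curves by their intercepts with a vertical line. Then $Dz\,A=\lambda Dz$, and (2.5) gives
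$$\mathcal D_z((1,p))=-\lambda'z_v\,\frac{d^2v}{du^2}\ne0.$$
Choose the sign of $z$ to make this positive. For $\zeta=e^{Kz}$, the form
$$\mathcal D_\zeta(\xi)=Ke^{Kz}\big(\mathcal D_z(\xi)+K\lambda(Dz\cdot\xi)^2\big)$$
is positive definite when $K$ is large. Hence
$$\partial_t\zeta(U)-\operatorname{div}(\lambda\nabla\zeta(U))\le-c|\nabla U|^2.\tag{4.4}$$

Apply the weak Harnack inequality to $\operatorname{ess\,sup}\zeta(U)-\zeta(U)$. It shows that $\zeta(V)$ is constant for every limit $V$ of $U(rx,r^2t)$ as $r\to\infty$. Since $V$ also satisfies (4.4), $V$ is constant. Lemma 5 now shows that $U$ is constant, a contradiction. ∎

**Proposition 7.** *If $U$ is bounded on $\Omega\times[0,T)$, it continues past $T$.*

*Proof.* Rescale any sequence of cylinders with radii tending to zero to unit size. By (4.1), a subsequence of the rescaled solutions converges strongly to a reaction-free ancient solution. The limit is defined on $\mathbb R^n$, or on a half-space with Neumann conditions. After even reflection, Theorem 2 shows that it is constant. Hence $[U]_r\to0$ as $r\to0$.

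Use (4.2) with the reaction added, Lemma 1 and (3.1). For a fixed small $\theta$ and all small $r$,
$$E_2(U;Q_{\theta r})\le\tfrac12E_2(U;Q_r)+Cr^2.$$
So $U$ is uniformly Hölder continuous up to $T$.

Now $Y=P(U)$ solves $Y_t=A(U)\Delta Y+A(U)R(U)$ with Neumann conditions. By (S3), $Y\in W^{2,1}_q$ up to $T$ for every finite $q$. Thus $\nabla U=A^{-1}\nabla Y$ is bounded, and Amann's criterion applies. ∎

It remains to prove boundedness. If it fails, there is a sequence of points $X_0=(x_0,t_0)$, with $t_0\to T$, such that
$$M:=s(X_0)=\max_{\overline\Omega\times[0,t_0]}s\longrightarrow\infty.\tag{4.5}$$
Whenever $M$ appears, we work on $t\le t_0$, and constants are independent of $M$.

## 5. The full system with $a,b\ge1$

For $\delta=0$, the negative root of $\mathcal F$ lies between $-\alpha$ and $-1/\beta$. It extends as a simple root to the axes, away from the origin. For general $\delta$ and large $s$, it is therefore a smooth function of $(U/s,\delta/s)$ with values in a compact subset of $(-\infty,0)$.

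For large $s$, let $\zeta(U)$ be the $u$-intercept of the corresponding characteristic curve through $U$. Scaling and smooth dependence for ODEs give
$$\zeta\asymp s,\qquad 0<\zeta_u,\zeta_v\le C.$$
By (2.5) the curves are concave, so $\mathcal D_\zeta((1,p))\ge0$.

At a large spatial maximum of $\zeta(U)$, we have $\nabla\zeta(U)=0$ and $\Delta\zeta(U)\le0$. This also holds on the boundary, by the Neumann condition. Each $\partial_iU$ is then parallel to $(1,p)$, and (2.2) gives
$$\partial_t\zeta(U)\le D\zeta\cdot R\le C\zeta(U).$$
Hence $U$ is bounded.

## 6. The full system with $\min(a,b)<1$ and $(a,b)\ne(0,0)$

By symmetry, assume $a<1$. Define $p_*$ and a ray $\Gamma$ as follows:

- if $b<1$, let $p_*=(1-a)/(1-b)$ and $\Gamma=\{v=p_*u\}$;
- if $b\ge1$, let $p_*=\infty$ and $\Gamma=\{u=0\}$.

We will show that large values of $U$ lie close to $\Gamma$.

On $I=(0,p_*)$, both $m$ and $1+\beta p$ are positive. For $b<1$, note that
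$$1+\beta p_*=\frac{a+b-2ab}{1-b}>0.$$
Let $g>0$ solve $mg'=(1+\beta p)g$ on $I$. Near zero,
$$g\asymp p^\gamma,\qquad \gamma=\frac1{1-\alpha}.$$
At the other endpoint, $g$ grows like a negative power of $p_*-p$ if $b<1$, exponentially if $b=1$, and like $p^{\beta/(\beta-1)}$ if $b>1$. These rates justify the integrals below at that endpoint.

Writing $\mathcal F_0=\mathcal F-\delta p$, we get from (2.3)
$$\partial_p\frac{pu-v}{g}=-\frac{\mathcal F_0}{mg}.\tag{6.1}$$

**Lemma 8.** *For every finite $q$, $\sup_{t<T}\|s(t)\|_{L^q}<\infty$. If $\alpha>0$, the same holds for $1/v$.*

*Proof.* Fix a large $N$. Write $\mathcal D^0_h(\xi)=\xi^TD^2h\,A_0\xi$.

*Step 1: a homogeneous entropy.* Define
$$h_+(U)=\int_I(pu-v)_+^N\,\frac{g^{1-N}}m\,dp.$$
This function is $C^2$ on $\{u\ge0,\ v>0\}$. Its Hessian form is
$$H(\xi)=\int_I(p\xi_1-\xi_2)^2k(p)\,dp,\qquad k=N(N-1)(pu-v)_+^{N-2}\frac{g^{1-N}}m.$$

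The difference of the off-diagonal entries of $D^2h_+A_0$ is $\int_I\mathcal F_0k\,dp$. By (6.1), the integrand is a constant multiple of $\partial_p\big[((pu-v)_+/g)^{N-1}\big]$, so the integral vanishes. Thus $D^2h_+A_0$ is symmetric, and
$$\mathcal D^0_{h_+}\ge\lambda_{\min}(A_0)\,H.\tag{6.2}$$
This form is positive definite in the open sector between the $u$-axis and $\Gamma$. If $b<1$, define $h_-$ on the other sector by exchanging the species. Otherwise put $h_-=0$.

Let $y$ be a nonzero linear form vanishing on $\Gamma$. On $\Gamma\setminus\{0\}$, the matrix $A_0$ is upper triangular in the coordinates $(s,y)$, with positive diagonal. So $h_1=s^N+Ks^{N-2}y^2$ has $\mathcal D^0_{h_1}>0$ near $\Gamma$ when $K$ is large. Multiply $h_1$ by a homogeneous cutoff equal to $1$ near $\Gamma$ and supported in a narrow cone. For small $\varepsilon_1>0$,
$$h_0=h_++h_-+\varepsilon_1h_1$$
satisfies $h_0\ge cs^N$. The form $\mathcal D^0_{h_0}$ is positive definite in the open quadrant and on $\Gamma\setminus\{0\}$.

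*Step 2: behaviour near the axes.* In a narrow cone $\Sigma=\{0<v\le\eta u\}$, we have $h_0=h_+$. Write $h=h_+$ in this step.

For small $p$, $g^{1-N}/m\asymp p^{-1-\gamma(N-1)}$, and so $k(2p)\ge ck(p)$. Fix a small $p_1$ and take $\eta\le p_1/2$. In the integrals for $h$ and its derivatives, the part over $p>p_1$ is bounded by a constant times the part over $p<p_1$. Comparing the integrands at $p$ and $2p$ gives
$$H(\xi)\asymp h_{uu}\xi_1^2+h_{vv}\xi_2^2,\qquad v|h_v|\le uh_u\le Ch.\tag{6.3}$$
For the last bound, use $pu\le2pu-v$ when $pu\ge v$. Also $u^2h_{uu}\ge h$ and $h_{vv}\ge ch_{uu}$. Together with Cauchy–Schwarz, these give
$$h|\xi|^2/s^2+(Dh\cdot\xi)^2/h\le CH(\xi).\tag{6.4}$$

The integral formulas give the following further information in $\Sigma$.

- If $\alpha\le0$, then $h_{uu}\le Cu^{N-2}$ and $h_{vv}\le Cu^{N-1}/v$.
- If $\alpha>0$, put $j=\gamma(N-1)-N$, which tends to infinity with $N$. The substitution $p=tv/u$ gives
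$$h\asymp u^2h_{uu}\asymp v^2h_{vv}\asymp u^{(j+1)/\alpha}v^{-j}.\tag{6.5}$$
- If $a=0$, then $\gamma=1/2$, and $h$ is $C^2$ up to the positive $u$-axis, with positive definite Hessian.

When $a>0$, we have $\lambda_{\min}(A_0)\ge cs$ in $\Sigma$. Thus (6.2) and (6.3) give $\mathcal D_h\ge(cs-C)H$.

When $a=0$, call $\Sigma$ *degenerate*. On the compact set $\{U\in\overline\Sigma,\ s=1,\ |\xi|=1\}$, the form $\mathcal D^0_h$ vanishes only at $v=0$, $\xi_2=0$. There $\mathcal D_h-\mathcal D^0_h=d_1h_{uu}\xi_1^2>0$. By homogeneity and compactness, $\mathcal D_h\ge0$ in $\Sigma$ for large $s$. In this case we also have
$$Dh\cdot R\le Cu^N+\big(C\eta(c_{21}+c_{22})-c\,c_{11}\big)u^{N+1}\le Ch\tag{6.6}$$
for small $\eta$. This is the only use of (H).

If $b<1$, the symmetric statements hold near the $v$-axis. On the remaining directions we use compactness. We conclude that, for some $L$ and all $s\ge L$, the form $\mathcal D_{h_0}$ is nonnegative and
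$$\mathcal D_{h_0}(\xi)\ge c\big(h_0|\xi|^2/s+s(Dh_0\cdot\xi)^2/h_0\big)\tag{6.7}$$
outside the degenerate cones with $\eta$ replaced by $\eta/2$.

*Step 3: a correction when $\alpha>0$.* Put $u_*=-\delta/\alpha$ and consider a function $\phi(u)v^{-j}$. In the variables $(\xi_1,\xi_2/v)$, its Hessian divided by $v^{-j}$ and the limit of $A$ as $v\to0$ are
$$\begin{pmatrix}\phi''&-j\phi'\\-j\phi'&j(j+1)\phi\end{pmatrix},\qquad\begin{pmatrix}\lambda_1&0\\1&\lambda_2\end{pmatrix},$$
where $\lambda_1=d_1+2au$ and $\lambda_2=d_2+u$.

Take first $\phi=|u-u_*|^{j/\alpha}$ and $u\ne u_*$. In the eigenbasis $(\alpha(u-u_*),1)$, $(0,1)$, the resulting quadratic form is
$$j\phi\,\big[(1-\alpha)\lambda_1X^2+(\lambda_1+\lambda_2)XY+(j+1)\lambda_2Y^2\big].$$
It is positive definite for large $j$, since $\lambda_1\asymp\lambda_2$.

If $u_*\ge0$, choose a compactly supported smooth $\phi_1\ge0$ with $\phi_1(u_*)=1$, $\phi_1'(u_*)=0$ and $\phi_1''(u_*)$ large. Its form is positive definite near $u_*$. Adding a small multiple of $\phi_1$ to $\phi$ makes both $\phi$ and its form positive for every $u\ge0$.

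Set $h_2=\chi(v)\phi(u)v^{-j}$, where $\chi\ge0$ equals $1$ near zero and vanishes for $v\ge1$. This function has three properties.

1. For $u$ in a bounded interval and $v$ sufficiently small, $\mathcal D_{h_2}\ge cv^{-j}(\xi_1^2+\xi_2^2/v^2)$.
2. For $u\ge1$, $|\mathcal D_{h_2}|\le Cu^{1+j/\alpha}v^{-j}(\xi_1^2/u^2+\xi_2^2/v^2)$. By (6.5), $\mathcal D_{h_2}=o(\mathcal D_{h_0})$ as $u\to\infty$.
3. $|Dh_2\cdot R|\le C(1+h_0+h_2)$, since $1+j/\alpha\le(j+1)/\alpha$.

Put $h_2=0$ if $\alpha\le0$. Define $h_3$ symmetrically if $1/2<b<1$, and put $h_3=0$ otherwise.

*Step 4: the estimate.* Let $\Phi(x)=x\log x-x$ and $h_B=\Phi(u)+\Phi(v)+3$. Then $h_B\ge1$ and
$$\mathcal D_{h_B}\ge d_1\xi_1^2/u+d_2\xi_2^2/v.$$
Set
$$h=h_0+K(h_2+h_3)+K'h_B.$$

Choose $K$ so that property 1 absorbs the singular errors from (6.5) on $\{s\le L\}$. By property 2, $K\mathcal D_{h_2+h_3}$ is dominated by $\frac12\mathcal D_{h_0}$ for very large $s$. The remaining errors are supported in a bounded set and are at least $-C(\xi_1^2/u+\xi_2^2/v)$. A large $K'$ absorbs them. Therefore
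$$\mathcal D_h\ge\tfrac12\mathbf 1_{\{s\ge L\}}\mathcal D_{h_0}.$$

Let $\psi=\chi_0\sqrt{sh_0}$. Here $\chi_0$ is a cutoff supported where (6.7) holds, equal to $1$ for $s\ge2L$ outside the degenerate cones, with $|D\chi_0|\le C/s$. By (6.3), (6.6), (6.7) and property 3,
$$(D\psi\cdot\xi)^2\le C\mathcal D_h(\xi),\qquad Dh\cdot R\le C(h+\psi^2).$$
Thus (2.2) gives
$$\frac d{dt}\int h+c\int|\nabla\psi(U)|^2\le C\int h+C\int\psi^2.$$

Use $\int\psi^2\le\varepsilon\int|\nabla\psi|^2+C_\varepsilon(\int\psi)^2$ and $(\int\psi)^2\le\int s\int h$. By (2.1) and Gronwall's inequality, $\int h$ is bounded. Finally, $h\ge cs^N$, and $h\ge cv^{-j}$ if $\alpha>0$. Since $N$ is arbitrary, the lemma follows. ∎

**Lemma 9.** *In the situation (4.5), $\sup_{\overline\Omega\times[0,t_0]}\operatorname{dist}(U,\Gamma)=o(M)$.*

*Proof.* Define
$$Z(p,U)=\frac{pu-v}{g(p)}+\delta\int_p^{p_*}\frac{t\,dt}{m(t)g(t)},\qquad z(U)=\sup_{p\in I}Z(p,U).$$
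By (6.1), $Z_p=-\mathcal F/(mg)$. Also $Z\to0$ as $p\to p_*$. Thus $z$ is finite and convex on the open quadrant.

Fix $\eta>0$; constants may now depend on $\eta$. On $\{s\le M,\ z>\eta M\}$, the supremum is attained at the positive root $p$ of $\mathcal F$. This root satisfies $p\le p_\eta<p_*$, because $p/g(p)\to0$ at $p_*$. If $\gamma<1$, the bound $Z\le CMp^{1-\gamma}+C$ also gives $p\ge c$ for large $M$. In every case,
$$g/m\le C.$$

On this set $z$ is smooth. Put $\ell=D_U\mathcal F=(1+\beta p)(p,-1)-m\,(1,0)$. Differentiation gives
$$Dz=\frac{(p,-1)}g,\qquad D^2z=\frac{\ell\otimes\ell}{mg\mathcal F_p},$$
and
$$\ell A=\lambda'\ell+\vartheta\,(p,-1),\qquad \vartheta=mu-(1+\beta p)\mathcal F_p.$$
By (2.4), $|\vartheta|\le C\mathcal F_p$ and $0<\mathcal F_p\le\lambda'$. Completing the square, we get
$$\mathcal D_z(\xi)\ge-\frac{\vartheta^2g}{4m\mathcal F_p\lambda'}(Dz\cdot\xi)^2\ge-C(Dz\cdot\xi)^2.$$

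Since $v/p\le\mathcal F_p\le C(1+s)$, we also have
$$|Dz\cdot R|\le C(1+s)^2p^{1-\gamma}\le S:=C(1+s)^2\Big(\frac{1+s}v\Big)^{(\gamma-1)_+}.$$
By Lemma 8, $S$ is bounded in $L^\infty_tL^q_x$ for every finite $q$.

For large $K$, the function $\varphi=\exp\big(K(z(U)-\eta M)_+\big)$ is therefore a weak Neumann subsolution of
$$\varphi_t-\operatorname{div}(\lambda\nabla\varphi)\le KS\varphi.$$
For large $M$, $\varphi(0)=1$. Global Moser iteration, which uses only the lower bound $\lambda\ge d_0$, gives $\varphi\le C$. Hence $z(U)\le\eta M+C_\eta$.

As $\eta$ is arbitrary, $(pu-v)_+=o(M)$ uniformly, for each fixed $p\in I$. Let $p\to p_*$. This gives $u=o(M)$ if $b\ge1$, and $(p_*u-v)_+=o(M)$ if $b<1$. In the latter case, exchanging the species gives the opposite bound. ∎

**Boundedness.** Put $V=U/M$ and $\sigma=V_1+V_2$, and use the time $\tau=Mt$. By Lemma 9,
$$\sigma_\tau=\Delta(\kappa\sigma^2+G)+O(1),\qquad\|G\|_\infty=o(1).$$
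Here $\kappa>0$ is the value of $au^2+2uv+bv^2$ at the point of $\Gamma$ with $s=1$.

Given $\eta>0$, choose first $\theta$ and then $r$ small in Lemma 4. Using Lemma 9 again, we obtain a fixed $r_0\le\eta$ such that $[V]_{r_0}\le\eta$ for all large $M$. By (2.1), $\langle\sigma\rangle_{Q_{r_0}}\to0$.

Whenever the mean $\bar V$ on a cylinder has $\bar V_1+\bar V_2\ge1/2$, it is close to $\Gamma\cap\{1/2\le s\le1\}$. So $M^{-1}A(M\bar V)$ lies in a fixed compact set of matrices with positive eigenvalues. Expand the flux around $\bar V$. Lemma 1 and (3.1), with $q=2$ and a fixed small $\theta$, give
$$E_{i+1}\le(\tfrac14+C\eta)E_i+Cr_i^2$$
whenever $\sigma_i\ge1/2$. Lemma 2 yields $1\le C(\eta+\eta^2)$, which is false for small $\eta$. Thus $U$ is bounded.

## 7. The full system with $a=b=0$

Here one eigenvalue of $A$ stays bounded while the other is of order $M$. We handle the two time scales by proving oscillation bounds that are powers of $1/M$.

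Assume (4.5), put $\varepsilon=1/M$, and denote $U/M$ again by $(u,v)$. Set $w=uv$ and $y=u-v$. Then $s\le1$ and
$$u_t=\Delta(d_1u+Mw)+\phi_1u,\qquad v_t=\Delta(d_2v+Mw)+\phi_2v,$$
where $-CM\le\phi_i\le\rho$. Consequently,
$$y_t=\operatorname{div}\Big(\lambda\nabla y+\delta\frac{\nabla w}s\Big)+\phi_1u-\phi_2v,\qquad\lambda=\frac{d_1u+d_2v}s.\tag{7.1}$$
The coefficient $\lambda$ lies between $d_1$ and $d_2$, and $|\nabla w|^2/s^2\le|\nabla w|^2/w$.

Below, $c>0$ denotes an exponent independent of $M$ that may decrease from line to line. Fix
$$k=\frac1{4(n+4)},\qquad r_0=\varepsilon^{1/2+k}.$$

**Step 1: two basic estimates.** In the original variables, put
$$S=e^{-\rho t}s,\qquad W=\int_0^te^{-\rho t'}(P_1+P_2)\,dt'.$$
Then $0\le S\le C_0+\Delta W$. Multiplication by $W_t\ge0$ gives $\iint(S-C_0)W_t\le0$. Since $W_t$ is bounded where $S\le C_0+1$, it follows that $\int W\le C$. Together with $-\Delta W\le C_0$, this gives $W\le C$. In the normalized variables,
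$$\langle s\rangle_{Q_r}\le C\varepsilon r^{-2},\qquad\langle w\rangle_{Q_r}\le C\varepsilon^2r^{-2}.\tag{7.2}$$

Next, with $\Phi(x)=x\log x-x$, direct computation gives
$$\frac{|\nabla w|^2}w\le\Delta\big(\Phi(w)+\varepsilon d_1\Phi(u)+\varepsilon d_2\Phi(v)\big)-\varepsilon\,\partial_t(\Phi(u)+\Phi(v))+C.$$
We may subtract any function of time inside the Laplacian. Test with a spatial cutoff and use that $\Phi$ is $\frac12$-Hölder on $[0,1]$. For any measurable $w_0(t)\in[0,1]$,
$$J(r):=r^{-n}\iint_{Q_r}\frac{|\nabla w|^2}w\le C\langle|w-w_0(t)|\rangle_{Q_{2r}}^{1/2}+C\varepsilon+Cr^2.\tag{7.3}$$

**Step 2: large scales.** We claim that
$$\langle s\rangle_{Q_r}\le C\varepsilon^{2k}\qquad\text{for }r\ge r_0.\tag{7.4}$$

Let $r_*=\varepsilon^{1/2-k}$. By (7.2) and (7.3), $J(r_*)\le C\varepsilon^{1/2}$. Since $\min(u,v)\le\sqrt w$, we can write
$$\phi_1u-\phi_2v=\phi y+F,\qquad \phi\le\rho,\qquad |F|\le CM\sqrt w.$$

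On $Q_{r_*}$, split $y=y_1+y_2$. Here $y_2$ solves the linear Neumann problem for $\partial_t-\operatorname{div}\lambda\nabla-\phi$ with zero initial data, and with the flux $\delta\nabla w/s$ and source $F$ restricted to $Q_{r_*}$. The energy estimate gives
$$\langle y_2^2\rangle_{Q_{r_*}}\le C\big(J(r_*)+r_*^4\langle F^2\rangle_{Q_{r_*}}\big)\le C\varepsilon^{1/2}.$$

The function $e^{-\rho t}|y_1|$ is a subsolution. So (S1) and (7.2) give $|y_1|\le C\varepsilon^{2k}$ on $Q_{r_*/2}$. Hence
$$\langle|y|\rangle_{Q_{r_0}}\le C\varepsilon^{2k}+C\varepsilon^{1/4-k(n+2)}\le C\varepsilon^{2k}.$$
Now use $s\le|y|+2\sqrt w$ and (7.2). Larger cylinders are handled by covering.

**Step 3: small dissipation at small scales.** We claim that
$$J(r)\le C\varepsilon^c\qquad\text{for }r\le r_0.\tag{7.5}$$

Rescale parabolically so that the cylinder is $Q_1(0,0)$. The reaction terms become $O(Mr^2)=O(1)$. By (7.3) and the local energy estimate for (7.1), both $\nabla y$ and the flux in (7.1) are bounded in $L^2$ on every unit cylinder. Integrate (7.1) from $t$ to $t+h'$ and test with $\chi^2(y(t+h')-y(t))$. On each unit cylinder this gives
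$$\iint|y(t+h')-y(t)|^2\le Ch',\qquad 0<h'\le1,\tag{7.6}$$
where the integration is restricted to $t+h'\le0$.

Set
$$K=\varepsilon^{-1/(2n+4)},\qquad h=\varepsilon K^2.$$
For $t_1\in(-5,-h)$, use the time $\tau=(t-t_1)/\varepsilon\in(0,K^2)$, and put $y_*=y(\cdot,t_1)$. We have
$$s_\tau=\Delta\big(2w+\varepsilon(d_1u+d_2v)\big)+O(\varepsilon),\qquad s=\sqrt{y^2+4w}.$$

We compare with the problem in which $y$ is frozen. Let $\tilde w$ be the Neumann solution, on the whole rescaled domain, of
$$\tilde w_\tau=\tilde s\,\Delta\tilde w,\qquad\tilde s=\sqrt{y_*^2+4\tilde w},\qquad\tilde w(0)=w(t_1).$$
The initial datum is smooth and positive, so this scalar problem has a classical solution. It satisfies $0<\tilde w\le1/4$, $\tilde s^2\le2$ and $\tilde s_\tau=2\Delta\tilde w$.

Apply Lemma 3 with
$$e=s-\tilde s,\qquad\pi=2(w-\tilde w)+\varepsilon(d_1u+d_2v),\qquad g=C(|y-y_*|+\varepsilon).$$
Integrating in $t_1$ and using (7.6), we obtain
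$$\int_{-5}^{-h}\frac1{K^2}\int_0^{K^2}\!\!\int_{B_2}|w-\tilde w|^2\,dx\,d\tau\,dt_1\le CK^n\sqrt h=\frac CK.\tag{7.7}$$

The derivative $Y=\tilde w_\tau$ satisfies
$$Y_\tau=\tilde s\Delta Y+2Y^2/\tilde s^2\ge\tilde s\Delta Y+Y^2.$$
The maximum principle gives $Y\ge-1/\tau$. Hence, for each $x$, the total variation of $\tilde w(x,\cdot)$ on $(K^2/4,K^2)$ is at most $C$.

Put $\bar w(\tau)=K^{-1}\int_{\tau-K}^\tau\tilde w$. For each $x$, the mean of $|\tilde w-\bar w|$ over $(K^2/2,K^2)$ is at most $C/K$. Also,
$$|\Delta\bar w|=\frac{|\tilde s(\tau)-\tilde s(\tau-K)|}{2K}\le \frac CK,$$
so $|\nabla\bar w|\le CK^{-1/2}$ by (S3).

Combine these bounds with (7.7). Each $t\in(-4,-h/2)$ belongs to $(t_1+h/2,t_1+h)$ for a set of $t_1$ of measure $h/2$. Fubini's theorem therefore gives
$$\int_{-4}^0\big\langle|w(t)-\langle w(t)\rangle_{B_2}|\big\rangle_{B_2}\,dt\le CK^{-1/2}+Ch.$$
Now (7.3) proves (7.5).

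**Step 4: oscillation of $y$.** On $Q_r$, $r\le r_0$, split $y=y_1+y_2$ as in Step 2, but treat the whole reaction as a source. By (7.5),
$$\langle y_2^2\rangle_{Q_r}\le C(J(r)+M^2r^4)\le C\varepsilon^c.$$
Applying (S1) to $y_1$, we get
$$E_1(y;Q_{\theta r})\le C\theta^{\gamma_0}+C\theta^{-(n+2)}\varepsilon^c.$$
Take $\theta$ to be a sufficiently small positive power of $\varepsilon$. This controls radii up to $\theta r_0$. For larger radii, (7.4) bounds the mean of $|y|$ by $C\theta^{-(n+2)}\varepsilon^{2k}$. Thus
$$E_1(y;Q)\le C\varepsilon^c\quad\text{on every cylinder }Q.\tag{7.8}$$

**Step 5: oscillation of $s$.** Call $B_r\times(t-\varepsilon r^2,t]$ a *fast cylinder*. It can be covered with bounded overlap by ordinary cylinders of radius $\sqrt\varepsilon\,r$. By (7.8) and $O(\log M)$ doublings of the radius, the mean of $y$ on each of these differs from its mean on $Q_{2r}$ by at most $C\varepsilon^c\log M$. So (7.8) also holds on fast cylinders, with a smaller $c$.

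In the time $\tau=Mt$,
$$s_\tau=\Delta\Big(\tfrac12s^2-\tfrac12y^2+\varepsilon(d_1u+d_2v)\Big)+O(1).$$
Apply Lemma 4, again with $\theta$ a small power of $\varepsilon$. It shows that $s$ has mean oscillation at most $C\varepsilon^c$ on all fast cylinders of radius at most $\varepsilon^{k/2}$.

Conversely, an ordinary cylinder of radius $r\le r_0$ is covered with bounded overlap by fast cylinders of radius $r$. Their means can be compared, in $O(\log M)$ steps, with the mean on a single fast cylinder of radius $2r\sqrt M\le2\varepsilon^k$. We conclude, for ordinary cylinders and $V=(u,v)$, that
$$[V]_{r_0}\le C\varepsilon^c.\tag{7.9}$$

**Step 6: contradiction.** Fix the exponent $c$ in (7.9). Choose $q\ge2$ with $(n+2)/q<\min(c,k)$, and put $\theta=\varepsilon$.

Consider a cylinder $Q_{r_i}(X_0)$, $r_i=\theta^ir_0$, whose mean $\bar V=(\bar u,\bar v)$ has $\bar u+\bar v\ge1/2$. The function $W=V-\bar V$ solves
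$$W_t=\Delta\Big(\bar AW+MW_1W_2\binom11\Big)+O(M),\qquad\bar A=\operatorname{diag}(d_1,d_2)+M\binom11(\bar v,\bar u).$$
The eigenvalues of $\bar A$ satisfy $\lambda_+\asymp M$ and $\lambda_-\asymp1$. Its left eigenvectors
$$\ell_+=(\bar v,\bar u)+O(\varepsilon),\qquad\ell_-=(1,-1)+O(\varepsilon)$$
are uniformly independent. Since $\ell_-\cdot(1,1)=O(\varepsilon)$, the components $f_\pm=\ell_\pm\cdot W$ satisfy
$$\partial_tf_\pm=\lambda_\pm\Delta(f_\pm+G_\pm)+O(M),\qquad|G_\pm|\le C|W|^2.$$

Apply Lemma 1 with $\Lambda=M$ to $f_+$ and with $\Lambda=1$ to $f_-$. By (3.1) and (7.9),
$$E_{i+1}\le C\big(\varepsilon^{1/2}+\varepsilon^{c-(n+2)/q}\big)E_i+C\varepsilon^{-(n+2)/q}Mr_i^2.$$
The coefficient of $E_i$ is at most $1/2$ for large $M$. By (7.4), Lemma 2 applies and gives
$$1\le C\varepsilon^{c-(n+2)/q}+C\varepsilon^{2k-2(n+2)/q}.$$
The right side tends to zero. Thus $U$ is bounded.

## 8. The triangular system

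By symmetry, assume $a_{21}=0$. The maximum principle bounds $v$, which solves the uniformly parabolic equation
$$v_t=\operatorname{div}\big((d_2+2a_{22}v)\nabla v\big)+R_2,\qquad|R_2|\le C(1+u).\tag{8.1}$$

**The case $a_{11}=0$.** Put $\mu=d_1+a_{12}v$. Let $f$ be the Neumann solution of $f_t=\Delta(\mu f)$ with $f(0)=u(0)$. By comparison, $0\le u\le e^{\rho t}f$.

The function $W=\int_0^t\mu f$ satisfies
$$\mu^{-1}W_t=f=u(0)+\Delta W.$$
By (S5), $W$ is uniformly Hölder continuous. Its regularity in time gives
$$\langle f\rangle_{Q_r}\le Cr^{\gamma_0-2}.$$
Multiplying the equation by $W_t$ also gives $\iint f^2\le C$.

On $Q_r$, subtract from $v$ the solution of the linear equation (8.1) with source $R_2\mathbf 1_{Q_r}$ and zero initial data. By the $L^1$ estimate, the subtracted function has mean absolute value at most $Cr^2\langle1+u\rangle_{Q_r}\le Cr^{\gamma_0}$. Hence (S1) gives
$$E_1(v;Q_{\theta r})\le C\theta^{\gamma_0}E_1(v;Q_r)+C_\theta r^{\gamma_0}.$$
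So $v$, and therefore $\mu$, is uniformly Hölder continuous.

Apply Lemma 1 to $f$, with $q=2$, $B=\langle\mu\rangle_{Q_r}$ and $G=(\mu-B)f$. Fix a small $\theta$. The means $f_i$ and excesses $E_i$ on $Q_{r_i}$, $r_i=\theta^ir_0$, satisfy
$$E_{i+1}\le\tfrac12E_i+Cr_i^{\gamma_0}(E_i+f_i),\qquad f_{i+1}\le f_i+C_1E_i.$$
Thus $Y_i=f_i+2C_1E_i$ obeys $Y_{i+1}\le(1+Cr_i^{\gamma_0})Y_i$. For fixed $r_0$, the $L^2$ bound controls $Y_0$ uniformly in the centre. Hence $f$ and $u$ are bounded.

**The case $a_{11}>0$.** For positive reaction coefficients this is the theorem of [HNP]. Our lemmas give a short proof in general.

Suppose $M=u(X_0)=\max_{t\le t_0}u\to\infty$. By (8.1) and (S1), the Hölder norm of $v$ is at most $CM$. So $\mu=(d_1+a_{12}v)/M$ tends uniformly to zero and has bounded Hölder norm. In the time $\tau=Mt$, the function $\sigma=u/M$ solves
$$\sigma_\tau=\Delta(a_{11}\sigma^2+\mu\sigma)+O(1).$$

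Given $\eta>0$, Lemma 4 provides a fixed $r_0\le\eta$ with $[\sigma]_{r_0}\le\eta$ for large $M$. By (2.1), $\langle\sigma\rangle_{Q_{r_0}}\to0$. On a cylinder with means $\bar\sigma\ge1/2$ and $\bar\mu$, apply Lemma 1 with
$$B=2a_{11}\bar\sigma+\bar\mu,\qquad G=a_{11}(\sigma-\bar\sigma)^2+(\mu-\bar\mu)\sigma.$$
For small $\eta$, this gives the hypothesis of Lemma 2 with $e_i=Cr_i^{\gamma_0}$. Therefore $1\le C(\eta+\eta^{\gamma_0})$, a contradiction.

**Proof of Theorem 1.** Sections 5–8 cover all $a_{ij}\ge0$ and show that $U$ is bounded if $T<\infty$. Proposition 7 then contradicts the maximality of $T$. Uniqueness and the stated regularity are part of Amann's local theorem. ∎
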